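\documentclass[11pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Pa}{\mathcal{P}}

\begin{document}
\title[The density hypothesis in the weight aspect]{The Sarnak--Xue Density Hypothesis in the Weight Aspect for Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a weight aspect form of the Sarnak--Xue Density Hypothesis for every closed hyperbolic manifold of dimension $n\geq4$, arithmetic or not. It follows that for $d<(n-1)/2$ the $d$-th cohomology with coefficients of highest weight at most $K$ has dimension $O(K^{\kappa+\epsilon})$ on a weighted average, where $\kappa\leq d^2\frac{n+1}{n-1}$. The trivial exponent is $d(n-d)$. For even $n\geq4d+2$ we obtain $\kappa=d^2$, which is optimal. The proof is unconditional. It combines the Selberg trace formula and the unitary dual of $SO(n,1)$ with an inequality between rectangular Schur functions at different scales. We give applications to the weight aspect of Gromov's conjecture on Betti numbers and to the holonomy of closed geodesics.
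\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The density hypothesis in the level and in the weight}

Let $G=SO_0(n,1)$ with $n\geq4$, let $\Gamma\leq G$ be a torsion-free cocompact lattice, and let $X=\Gamma\backslash\mathbb{H}^n$. For an irreducible unitary representation $\pi$ of $G$, write $m(\pi)$ for its multiplicity in $L^2(\Gamma\backslash G)$. Write $r(\pi)$ for the infimum of those $r\geq2$ for which the $SO(n)$-finite matrix coefficients of $\pi$ lie in $L^r(G)$.

\begin{conjecture}[Sarnak--Xue \cite{SX}]\label{conj:SX}
If $X$ runs over the principal congruence covers of a fixed arithmetic manifold, then $m(\pi)\ll_{\pi,\epsilon}\vol(X)^{\frac{2}{r(\pi)}+\epsilon}$.
\end{conjecture}

For cohomological $\pi$ this becomes Gromov's conjecture
\begin{equation}\label{eq:Gromov}
\dim H^d(X;\mathbb{C})\ll\vol(X)^{\frac{2d}{n-1}+\epsilon},\qquad d<\tfrac{n-1}{2}.
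\end{equation}
Cossutta and Marshall \cite{CM} proposed that the true rate is the smaller one produced by theta lifts, and proved this for $p$-adic towers in low degrees. Evra, Gerbelli-Gauthier and Gustafsson \cite{EGG}, whose paper is our starting point, proved both predictions for a class of congruence hyperbolic $4$-manifolds, conditionally on the endoscopic classification. See \cite{MS} for unitary groups and \cite{AB} for $SL_n$. All of these works depend on the arithmetic of $\Gamma$.

In this paper the manifold is fixed and the coefficient system $V$ grows, so that $\dim V$ plays the role of the volume. This is the \emph{weight aspect}. It has been studied mostly for $SL_2$, where the representations involved are tempered. For lattices in $SL_2(\mathbb{C})$, Finis, Grunewald and Tirao \cite{FGT} saved a logarithm using the trace formula. In the arithmetic case Marshall \cite{Mar} saved a power and Fu \cite{Fu} found the sharp bound, both by $p$-adic methods. Sarnak asked what happens for non-arithmetic lattices; see Guerrero S\'anchez and Souza \cite{GS}. For $SO(n,1)$, non-vanishing theorems were proved by Millson \cite{Mil}. For density theorems in the related spectral aspect, see \cite{AJ}.

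We show that in the weight aspect the density hypothesis does not require arithmeticity. Moreover, in low degrees the growth rate of theta lifts is an upper bound for \emph{every} closed hyperbolic manifold of even dimension.

\begin{notation}
Throughout,
\[
\rho=\frac{n-1}{2},\qquad k=\lfloor\rho\rfloor,\qquad\delta=\begin{cases}0& n\text{ odd},\\ 1& n\text{ even},\end{cases}
\]
so that $n-1=2k+\delta$. We write $\Pa_c$ for the set of partitions with at most $c$ non-zero parts, and $a(\tau)$ for the number of non-zero parts of $\tau$. Fix $\iota>0$ smaller than the length of every closed geodesic of $X$. Unless stated otherwise, the constants in $\ll$, $\asymp$ and $O(\cdot)$ depend only on $n$, $\iota$ and $\epsilon$.
\end{notation}

\subsection{Scope}

We use no unproved hypothesis, and in particular no part of the endoscopic classification. Our bounds are linear in $\vol(X)$, so they say nothing about Conjecture~\ref{conj:SX} itself. We also do not treat the middle degrees, where the cohomology is tempered. The main theorems are averages over the weight. The bound for an individual weight requires regularity, and in one family of cases it falls slightly short of the exponent in \eqref{eq:Gromov}.

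\subsection{Results}

The non-tempered irreducible unitary representations of $G$ are Langlands quotients $J(\tau,s)$, where $\tau\in\Pa_k$ is a highest weight of $SO(n-1)$ and $0<s\leq\rho$. They satisfy $2/r(\pi)=1-s/\rho$. Consider all representations with $\tau_1\leq K$ and bounded continuous parameter, each counted $\dim\tau$ times. The Plancherel mass of this family is $\asymp K^{k(n+\delta)}$. Our first result is the density hypothesis for this family.

\begin{thm}[Density hypothesis in the weight aspect]\label{thm:density}
Let $X$ be any closed oriented hyperbolic $n$-manifold. For $K\geq1$ and $r>2$,
\[
\sum_{\tau_1\leq K}\dim\tau\sum_{s:\ r(J(\tau,s))\geq r}m(J(\tau,s))\ll\vol(X)\left(K^{k(n+\delta)}\right)^{\frac2r+\epsilon}.
\]
\end{thm}

This is the case $c=k$ of Theorem~\ref{thm:main}, which treats the family $\tau\in\Pa_c$ for each $c$. The other cases control cohomology.

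Let $1\leq d<\rho$. For $\mu\in\Pa_d$, let $V_\mu$ be the irreducible finite-dimensional representation of $G$ of highest weight $(\mu_1,\ldots,\mu_d,0,\ldots,0)$. No other irreducible representation of $G$ gives cohomology in degree $d$. Put
\[
h^d(\mu)=\dim H^d(X;V_\mu),\qquad w(\mu)=\prod_{i<j\leq d}(l_i^2-l_j^2)\prod_{i\leq d}l_i^{\delta},\qquad l_i=\mu_i+\tfrac{n+1}{2}-i.
\]
For $\mu_1\leq K$, a triangulation of $X$ gives $h^d(\mu)\ll\vol(X)\dim V_\mu\ll\vol(X)K^{d(n-d)}$.

\begin{thm}\label{thm:cohomology}
Let $X$ be any closed oriented hyperbolic $n$-manifold and let $1\leq d<\rho$. Then
\[
\frac{\sum_{\mu_1\leq K}w(\mu)h^d(\mu)}{\sum_{\mu_1\leq K}w(\mu)}\ll\vol(X)K^{\kappa+\epsilon},\qquad
\kappa=\begin{cases}
d^2& n\text{ even},\ n\geq4d+2,\\[2pt]
d^2\frac{n+3}{n-1}-d& n\text{ even},\ n\leq4d,\\[2pt]
d^2\frac{n+1}{n-1}& n\text{ odd}.
\end{cases}
\]
In all cases $\kappa\leq d^2\frac{n+1}{n-1}$.
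\end{thm}

For example, if $n\geq6$ is even then $\sum_{\mu\leq K}h^1(\mu)\ll\vol(X)K^{2+\epsilon}$, whereas the trivial bound is $\vol(X)K^n$. The exponent $d^2$ is the growth rate of Siegel cusp forms of genus $d$, and Li's work on theta lifts shows that it cannot be lowered.

\begin{prop}\label{prop:sharp}
For $n\geq4d+2$ there is a closed arithmetic hyperbolic $n$-manifold $X$ for which the average in Theorem~\ref{thm:cohomology} is $\gg_XK^{d^2}$.
\end{prop}

Thus for $n\geq 4d+2$ our exponent is optimal if $n$ is even, and is within a factor $\frac{n+1}{n-1}$ of optimal if $n$ is odd.

We next state the analogue of \eqref{eq:Gromov} for a single weight. Fix $\varrho>0$. Call $0\neq\mu\in\Pa_d$ \emph{regular} if $\mu_i-\mu_{i+1}\geq\varrho\mu_1$ for $1\leq i\leq d$, where $\mu_{d+1}=0$. For such $\mu$ we have $\dim V_\mu\asymp_\varrho\mu_1^{d(n-d)}$.

\begin{thm}[Gromov's bound in the weight aspect]\label{thm:Gromov}
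Let $X$ be any closed oriented hyperbolic $n$-manifold and let $1\leq d<\rho$. If $n\geq7$ is odd, assume $d\geq2$. Then for regular $\mu$,
\[
\dim H^d(X;V_\mu)\ll_\varrho\vol(X)\,(\dim V_\mu)^{\frac{2d}{n-1}+\epsilon}.
\]
\end{thm}

In the excluded case Theorem~\ref{thm:cohomology} gives $h^1(\mu)\ll\vol(X)\mu^{2+\frac{2}{n-1}+\epsilon}$, where Gromov's exponent would be $2$. A further application, to the holonomy of closed geodesics, is Corollary~\ref{cor:holonomy}.

\subsection{Strategy}

The closed geodesics of length about $\log T$ define, through their holonomies, a positive measure $\nu_T$ on $SO(n-1)$. By the trace formula, its Fourier coefficient at $\tau$ counts the non-tempered representations $J(\tau,s)$, up to an error. This is the setting of Sarnak and Wakayama \cite{SW}. As in \cite{SX}, a density theorem amounts to an upper bound on the geometric side. Here we must show that few geodesics have many small holonomy angles. For a non-arithmetic lattice there is no way to count them directly.

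We use instead a feature of the unitary dual: if $\tau$ has $a$ parts, then $s\leq\rho-a$. So the coefficients with many parts decay quickly in $T$. We construct non-negative functions $F_{c,N}$ which detect $c$ angles of size at most $N^{-1/2}$, and whose Fourier expansions involve only partitions with at most $c$ parts. We then bound $F_{c,N}$ pointwise by two such functions at coarser scales, one with the same $c$ and one with $c+1$. Integrating against $\nu_T$ bounds the multiplicities at one scale by those at smaller scales. The exponents match in such a way that no largest violation of the theorem can exist.

\subsection{Outline of the paper}

Section~\ref{sec:prelim} recalls the representation theory of $G$, and Section~\ref{sec:trace} the trace formula. The functions $F_{c,N}$ are studied in Section~\ref{sec:test}. Section~\ref{sec:mult} proves the main theorem, and Section~\ref{sec:coh} deduces Theorems~\ref{thm:cohomology} and~\ref{thm:Gromov}. Section~\ref{sec:appl} proves Proposition~\ref{prop:sharp} and gives the application to holonomy.

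\section{Preliminaries}\label{sec:prelim}

This section fixes notation and records the classical facts that we need.

\subsection{Characters of $SO(n-1)$}

Let $M=SO(n-1)$. An element $g\in M$ has $k$ rotation angles $0\leq\theta_1\leq\cdots\leq\theta_k\leq\pi$. Put
\[
x_j=\sin^2(\theta_j/2),\qquad y_j=1-x_j,
\]
so that $0\leq x_1\leq\cdots\leq x_k\leq1$.

For $\tau\in\Pa_k$ let $\chi_\tau$ be the irreducible character of $M$ of highest weight $\tau$. If $\delta=0$ and $\tau_k>0$, we instead let $\chi_\tau$ be the sum of the two characters of highest weights $(\tau_1,\ldots,\tau_{k-1},\pm\tau_k)$.

For $l\in\frac\delta2+\mathbb{Z}_{\geq0}$ define $C_l$ as follows. If $\delta=1$, then $C_l(\theta)=\sin(l\theta)/\sin(\theta/2)$. If $\delta=0$, then $C_0=1$ and $C_l(\theta)=2\cos(l\theta)$ for $l>0$. In both cases $C_l$ is a polynomial of degree $l-\frac\delta2$ in $y=\cos^2(\theta/2)$. The Weyl character formula reads
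\begin{equation}\label{eq:Weyl}
\chi_\tau=\frac{\det\left(C_{l_i}(\theta_j)\right)}{\det\left(C_{\rho-i}(\theta_j)\right)},\qquad l_i=\tau_i+\rho-i.
\end{equation}
The denominator is a constant multiple of $\det(y_j^{k-i})$.

\begin{defn}
For $1\leq c\leq k$ and $\tau\in\Pa_c$, put
\[
W_c(\tau)=\prod_{i<j\leq c}(l_i^2-l_j^2)\prod_{i\leq c}l_i^\delta,\qquad P(\tau)=\chi_\tau(1)\prod_{i\leq k}(1+\tau_i)^2.
\]
Let $\sigma\cup1^j$ be the partition obtained from $\sigma$ by appending $j$ parts equal to $1$. Write $\sigma\prec\tau$ if $\tau=\sigma\cup1^j$ with $j\geq1$.
\end{defn}

\begin{lem}\label{lem:weights}
Let $\tau\in\Pa_c$.
\begin{enumerate}
\item $\chi_\tau(1)\asymp W_c(\tau)\prod_{i\leq c}(1+\tau_i)^{2(k-c)}$.
\item If $\sigma\prec\tau$, then $W_c(\sigma)\asymp W_c(\tau)$ and $P(\sigma)\asymp P(\tau)$.
\item If $\tau\in\Pa_a$ with $1\leq a\leq c$, then $W_c(\tau)\ll(1+\tau_1)^{2a(c-a)}W_a(\tau)$.
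\end{enumerate}
\end{lem}

\begin{proof}
The Weyl dimension formula gives $\chi_\tau(1)\asymp W_k(\tau)$. If $i<j$ and $\tau_j=0$, then $l_i^2-l_j^2\asymp(1+\tau_i)^2$. This proves (1) and (3). For (2), each of the factors $l_i\pm l_j$ and $l_i^\delta$ is at least $\frac12$, and changes by at most $2$ from $\sigma$ to $\tau$.
\end{proof}

\subsection{Unitary and cohomological representations}

Let $I(\tau,s)$ be the normalized principal series of $G$ attached to the representation $\tau$ of $M$ and to $s\in\mathbb{C}$. We scale $s$ so that the trivial representation is a quotient of $I(0,\rho)$. For $s>0$, let $J(\tau,s)$ be the Langlands quotient of $I(\tau,s)$.

\begin{thm}[\cite{Hir,KS}, see also \cite{Col}]\label{thm:dual}
A tempered irreducible representation of $G$ is a discrete series or a unitary principal series. The non-tempered irreducible unitary representations are the $J(\tau,s)$ with $\tau\in\Pa_k$ and
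\[
0<s\leq\rho-a(\tau).
\]
If $s<\rho-a(\tau)$, then $J(\tau,s)=I(\tau,s)$. At the endpoint, with $a=a(\tau)$, we have
\[
J(\tau,\rho-a)=\sum_{j=0}^{k-a}(-1)^jI(\tau\cup1^j,\rho-a-j)
\]
in the Grothendieck group modulo discrete series.
\end{thm}

Matsushima's formula and the classification of cohomological representations give the following.

\begin{prop}[{\cite[Chapters VI and VII]{BW}}]\label{prop:Matsushima}
Let $1\leq d<\rho$, $\mu\in\Pa_d$ and $\tau=(\mu_1+1,\ldots,\mu_d+1)$. Then $h^d(\mu)=m(J(\tau,\rho-d))$.
\end{prop}

With this notation, $w(\mu)=W_d(\tau)$.

\section{The trace formula}\label{sec:trace}

In this section we express the Fourier coefficients of the holonomy distribution through the non-tempered spectrum.

\subsection{The formula for one $M$-type}

Every $1\neq\gamma\in\Gamma$ has a length $\ell_\gamma>0$ and a holonomy $g_\gamma\in M$, defined up to conjugacy. Let $\gamma_0$ be the primitive element of which $\gamma$ is a positive power, and put
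\[
D_\gamma=e^{\rho\ell_\gamma}\det(1-e^{-\ell_\gamma}g_\gamma)>0,\qquad\bar m(\tau,s)=\frac{m(J(\tau,s))}{\vol(X)}.
\]
For an even $\phi\in C_c^\infty(\mathbb{R})$, write $\hat\phi(t)=\int\phi(u)e^{itu}du$. The next statement is the Selberg trace formula \cite{Wal}; compare \cite{BO,SW}.

\begin{prop}\label{prop:trace}
Let $\tau\in\Pa_k$. There are a positive measure $\Theta_\tau$ on $\mathbb{R}$ and a function $p_\tau(t)\ll P(\tau)(1+|t|)^{n-1}$ such that for all even $\phi\in C_c^\infty(\mathbb{R})$,
\begin{multline*}
\int\hat\phi\,p_\tau\,dt+\frac{1}{\vol(X)}\sum_{[\gamma]\neq1}\frac{\ell_{\gamma_0}\phi(\ell_\gamma)}{D_\gamma}\chi_\tau(g_\gamma)\\
=\int\hat\phi\,d\Theta_\tau+\sum_{s>0}\bar m(\tau,s)\hat\phi(is)+\sum_{\sigma\prec\tau}\pm\,\bar m(\sigma,\rho-a(\sigma))\,\hat\phi\bigl(i(\rho-a(\tau))\bigr).
\end{multline*}
\end{prop}

\begin{proof}
By the invariant Paley--Wiener theorem \cite{CD}, there is an $f\in C_c^\infty(G)$ with the following traces. Its trace on $I(\sigma,it)$ is $\hat\phi(t)$ if $\sigma$ is a constituent of $\chi_\tau$, and is zero for all other $\sigma$. Its trace on every discrete series is zero.

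Apply the trace formula to $f$ and divide by $\vol(X)$. The identity term is given by the Plancherel formula, whose density is $\ll\chi_\tau(1)|t|^\delta\prod_i(t^2+l_i^2)$. The orbital integrals are given by Fourier inversion on $M\times\mathbb{R}$. This yields the left side.

On the spectral side, the unitary principal series define $\Theta_\tau$. By Theorem~\ref{thm:dual}, the non-tempered representations contribute the last two sums.
\end{proof}

\subsection{The holonomy measure}

Fix a non-zero even function $\psi\geq0$ in $C_c^\infty(-\iota/2,\iota/2)$, and let $\phi_0=\psi*\psi$. Then $\phi_0\geq0$ and $\hat\phi_0\geq0$ on $\mathbb{R}$. Also $\hat\phi_0(is)\asymp1$ for $0\leq s\leq\rho$.

\begin{defn}
For $T\geq1$, put
\[
\nu_T=\frac{T^{-\rho}}{\vol(X)}\sum_{[\gamma]\neq1}\frac{\ell_{\gamma_0}\,\phi_0(\ell_\gamma-\log T)}{D_\gamma}\,\langle g_\gamma\rangle,\qquad Z_\tau(T)=\sum_{s>0}\bar m(\tau,s)\,T^{s-\rho}.
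\]
Here $\langle g\rangle$ is the invariant probability measure on the $O(n-1)$-conjugacy class of $g$. Thus $\nu_T$ is a positive measure on $M$.
\end{defn}

Theorem~\ref{thm:dual} gives the decay on which our argument rests:
\begin{equation}\label{eq:decay}
Z_\tau(T)\leq(T'/T)^{a(\tau)}Z_\tau(T')\qquad\text{for }T\geq T'.
\end{equation}
In the other direction, $Z_\tau(T)\leq(T'/T)^\rho Z_\tau(T')$ for $T\leq T'$.

\begin{lem}\label{lem:Fourier}
For $T\geq1$ we have $Z_\tau(T)\ll P(\tau)$, and
\begin{equation}\label{eq:Fourier}
\nu_T(\chi_\tau)=Z^*_\tau(T)+O\Bigl(T^{-1}\sum_{\sigma\prec\tau}Z_\sigma(T)\Bigr)+O\bigl(P(\tau)T^{-\rho}\bigr),
\end{equation}
where $Z^*_\tau(T)\geq0$ and $Z^*_\tau(T)\asymp Z_\tau(T)$. In particular, $\nu_T(1)\ll1$.
\end{lem}

\begin{proof}
First apply Proposition~\ref{prop:trace} to $\phi_0$. The sum over $\gamma$ vanishes, so
\[
\int\hat\phi_0\,d\Theta_\tau+Z_\tau(1)\ll P(\tau)+\sum_{\sigma\prec\tau}Z_\sigma(1).
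\]
By induction on $a(\tau)$ and Lemma~\ref{lem:weights}(2), both terms on the left are $\ll P(\tau)$. This proves the first claim.

Next take $\phi(u)=\phi_0(u-\log T)+\phi_0(u+\log T)$, and divide by $T^\rho$. The sum over $\gamma$ becomes $\nu_T(\chi_\tau)$. On $\mathbb{R}$ we have $|\hat\phi|\leq2\hat\phi_0$, so the two integrals contribute $O(P(\tau)T^{-\rho})$. Finally $\hat\phi(is)\asymp T^s$ for $0\leq s\leq\rho$, and $a(\tau)\geq a(\sigma)+1$ for $\sigma\prec\tau$. This gives \eqref{eq:Fourier}. The last claim is the case $\tau=0$.
\end{proof}

\section{Explicit test functions on $SO(n-1)$}\label{sec:test}

In this section we introduce the test functions and prove the inequality between scales. Let $1\leq c\leq k$, and let $N$ be a large integer.

\begin{defn}
Let $s_{(N^c)}$ be the Schur polynomial of the partition with $c$ parts equal to $N$. For $g\in M$, put
\[
F_{c,N}(g)=\frac{s_{(N^c)}(y_1,\ldots,y_k)}{s_{(N^c)}(1,\ldots,1)}.
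\]
\end{defn}

\subsection{Pointwise bounds}

\begin{lem}\label{lem:pointwise}
Let $\Psi_{c,N}=\prod_{j=1}^k(1+Nx_j)^{-c}$. Then
\[
0\leq F_{c,N}\ll e^{-Nx_c/2}\,\Psi_{c,N}.
\]
If $x_c\leq1/N$, then $F_{c,N}\gg\Psi_{c,N}$.
\end{lem}

\begin{proof}
Let $E\subset\mathbb{C}^k$ be a uniformly random subspace of dimension $c$, and let $x_E$ be the compression of $\mathrm{diag}(x_1,\ldots,x_k)$ to $E$. In the representation $(N^c)$ of $GL_k$, the matrix coefficient of the highest weight vector is the $N$-th power of the principal $c\times c$ minor. Averaging over $U(k)$ gives the classical formula
\[
F_{c,N}=\mathbb{E}\,\det(1-x_E)^N.
\]
Since $0\leq x_E\leq1$, we have
\begin{equation}\label{eq:det}
\max(0,1-\tr x_E)\leq\det(1-x_E)\leq e^{-\tr x_E}.
\end{equation}

Realize $E$ as the column space of a $k\times c$ standard complex Gaussian matrix $Y$ with rows $Y_j$. Then $E$ is independent of $Y^*Y$, and
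\[
\tr x_E=\sum_jx_jp_j,\qquad p_j=Y_j(Y^*Y)^{-1}Y_j^*\leq1.
\]

For the upper bound, choose $C$ so that $Y^*Y\leq C$ with probability at least $\frac12$. On this event $p_j\geq|Y_j|^2/C$. By independence,
\[
\mathbb{E}\,e^{-N\tr x_E/2}\leq2\,\mathbb{E}\,e^{-N\sum_jx_j|Y_j|^2/(2C)}=2\prod_j\Bigl(1+\frac{Nx_j}{2C}\Bigr)^{-c}.
\]
Also $\tr x_E\geq x_1+\cdots+x_c\geq x_c$ for every $E$. The upper bound now follows from \eqref{eq:det}.

For the lower bound, let $x_c\leq1/N$. Consider the event that the top $c\times c$ block of $Y$ has all singular values at least $1$, and that $|Y_j|^2\leq(1+Nx_j)^{-1}$ for all $j>c$. Its probability is $\gg\Psi_{c,N}$. On this event $Y^*Y\geq1$, so $p_j\leq|Y_j|^2$. Hence $x_jp_j\leq1/N$ for every $j$, and $\det(1-x_E)^N\geq(1-k/N)^N\gg1$.
\end{proof}

\begin{prop}[Inequality between scales]\label{prop:scales}
Fix $0<\eta<\frac{1}{k+1}$. Let $N'=\lfloor N^{1-\eta}\rfloor$ and $N''=\lfloor N^{c/(c+1)}\rfloor$. Then, everywhere on $M$,
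\[
F_{c,N}\ll\Bigl(\frac{N'}{N}\Bigr)^{c(k-c)}F_{c,N'}+F_{c+1,N''}+e^{-N^\eta/2},
\]
where the middle term is omitted if $c=k$.
\end{prop}

\begin{proof}
Note that $N''\leq N'$. We apply Lemma~\ref{lem:pointwise} in three cases.

If $x_c>1/N'$, then $F_{c,N}\ll e^{-N^\eta/2}$.

Suppose that $c<k$ and $x_{c+1}\leq1/N''$. For $0\leq x\leq1$,
\[
(1+N''x)^{c+1}\ll1+N^cx^{c+1}\leq(1+Nx)^c.
\]
Hence $F_{c,N}\ll\Psi_{c,N}\ll\Psi_{c+1,N''}\ll F_{c+1,N''}$.

In the remaining case $x_j\leq1/N'$ for $j\leq c$, and $x_j>1/N''\geq1/N'$ for $j>c$. Therefore
\[
F_{c,N}\ll\prod_{j>c}(Nx_j)^{-c}\asymp\Bigl(\frac{N'}{N}\Bigr)^{c(k-c)}\Psi_{c,N'}\ll\Bigl(\frac{N'}{N}\Bigr)^{c(k-c)}F_{c,N'}.\qedhere
\]
\end{proof}

\subsection{Fourier coefficients}

Put $\xi=k+\delta-\frac12$, and write $F_{c,N}=\sum_\tau b(\tau)\chi_\tau$.

\begin{prop}\label{prop:coefficients}
The coefficients $b(\tau)$ vanish for $\tau\notin\Pa_c$. For $\tau\in\Pa_c$ they satisfy:
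\begin{enumerate}
\item $0\leq b(\tau)\ll N^{-c\xi}\,W_c(\tau)\,e^{-\tau_1^2/(3N)}$;
\item $b(\tau)\gg N^{-c\xi}\,W_c(\tau)$ if $\tau_1\leq\sqrt N$;
\item $b(\tau)\ll b(\sigma)$ if $\sigma\prec\tau$;
\item $\sum_\tau b(\tau)P(\tau)\ll N^c$.
\end{enumerate}
\end{prop}

\begin{proof}
The binomial theorem gives $y^q=\sum_lA(q,l)C_l$, with
\[
A(q,l)=\frac{4^{-q}\,(2q)!\,(2l)^\delta}{(q+\frac\delta2+l)!\,(q+\frac\delta2-l)!}.
\]
Here $1/j!=0$ for $j<0$. We have $s_{(N^c)}=\det(y_j^{q_i})/\det(y_j^{k-i})$, where $q_i=N+k-i$ for $i\leq c$ and $q_i=k-i$ for $i>c$. By \eqref{eq:Weyl} and the Cauchy--Binet formula, $b(\tau)$ equals $\det(A(q_i,l_j))_{i,j\leq k}$ up to a factor independent of $\tau$.

The last $k-c$ rows of this matrix vanish in every column $j$ with $\tau_j+k-j\geq k-c$. This includes the first $c$ columns. If $\tau_{c+1}>0$ it also includes column $c+1$, and then the determinant is zero. If $\tau\in\Pa_c$, the matrix is block triangular, and its lower diagonal block does not depend on $\tau$.

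To compute the upper block, put $L=N+\rho-1$ and $H(l)=1/((L+l)!(L-l)!)$. For $i\leq c$, the entry $A(q_i,l)$ is a constant multiple of
\[
l^\delta H(l)\prod_{t=0}^{i-2}\bigl((L-t)^2-l^2\bigr).
\]
The product is a polynomial of degree $i-1$ in $l^2$, so we obtain a Vandermonde determinant. Hence, for some constant $b_*$,
\[
b(\tau)=b_*\,W_c(\tau)\,\mathcal{E}(\tau),\qquad\mathcal{E}(\tau)=\prod_{i\leq c}\frac{H(l_i)}{H(\rho-i)}.
\]

For $l\leq L$ we have $H(l+1)/H(l)=1-\frac{2l+1}{L+l+1}$. It follows that $\mathcal{E}$ is non-increasing in each $\tau_i$, that $0\leq\mathcal{E}(\tau)\leq e^{-\tau_1^2/(3N)}$, and that $\mathcal{E}(\tau)\gg1$ for $\tau_1\leq\sqrt N$.

The polynomial $W_c$ has degree $c^2-c+\delta c$. So by Lemma~\ref{lem:weights}(1),
\[
\sum_{\tau\in\Pa_c}W_c(\tau)\mathcal{E}(\tau)\chi_\tau(1)\asymp(\sqrt N)^{\,2(c^2-c+\delta c)+2c(k-c)+c}=N^{c\xi}.
\]
Since $F_{c,N}(1)=1$, the constant $b_*$ is positive and $b_*\asymp N^{-c\xi}$. This proves (1) and (2), and (3) follows from Lemma~\ref{lem:weights}(2). Inserting the factor $\prod_{i\leq c}(1+\tau_i)^2$ in the last sum gives (4).
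\end{proof}

\section{Bounds on multiplicities}\label{sec:mult}

In this section we prove the main theorem. For $1\leq c\leq k$, put
\[
e_c=\max\Bigl\{c+\delta-\frac12,\ \frac{c(n+\delta)}{n-1}\Bigr\}.
\]

\begin{thm}\label{thm:main}
For $1\leq c\leq k$, $K\geq1$ and $0<s_0\leq\rho$,
\[
\sum_{\tau\in\Pa_c,\ \tau_1\leq K}W_c(\tau)\sum_{s\geq s_0}m(J(\tau,s))\ll\vol(X)\,K^{2e_c(\rho-s_0)+\epsilon}.
\]
\end{thm}

If $\delta=0$, the second entry in the definition of $e_c$ is always the larger one. With this remark the following properties are immediate:
\begin{equation}\label{eq:e}
\begin{gathered}
\rho e_c\geq c(\xi+1),\qquad e_c\geq c+\delta-\tfrac12,\\
e_c/c\ \text{ is non-increasing in }c,\qquad e_c-c\ \text{ is non-decreasing in }c.
\end{gathered}
\end{equation}

\subsection{Spectral and geometric sums}

Define
\[
B_c(K,T)=\sum_{\tau\in\Pa_c,\ \tau_1\leq K}W_c(\tau)Z_\tau(T),
\]
and let $B_{c,a}(K,T)$ be the part of this sum with $a(\tau)=a$. Define also
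\[
Q_c(N,T)=N^{c\xi}\,\nu_T(F_{c,N}),\qquad Q_c^+(N,T)=N^{c\xi}\sum_\tau b(\tau)\,|\nu_T(\chi_\tau)|.
\]

\begin{lem}\label{lem:compare}
For large $N$ and $T\geq N^{e_c}$,
\[
B_c(\sqrt N,T)\ll1+Q_c(N,T),\qquad Q_c(N,T)\leq Q_c^+(N,T)\ll1+B_c(\sqrt N\log N,T).
\]
\end{lem}

\begin{proof}
Let $S=N^{c\xi}\sum_\tau b(\tau)Z_\tau(T)$. Multiply \eqref{eq:Fourier} by $N^{c\xi}b(\tau)$ and sum over $\tau$. The main terms sum to $\asymp S$. By Proposition~\ref{prop:coefficients}(3), the first error terms sum to $O(S/T)$, which is absorbed because $T$ is large. By Proposition~\ref{prop:coefficients}(4) and \eqref{eq:e}, the second error terms sum to $O(N^{c(\xi+1)}T^{-\rho})=O(1)$. Hence $S\ll1+Q_c$ and $Q_c^+\ll1+S$.

By Proposition~\ref{prop:coefficients}(2) we have $B_c(\sqrt N,T)\ll S$. By part (1) of that proposition and the bound $Z_\tau(T)\ll P(\tau)$, the terms with $\tau_1>\sqrt N\log N$ contribute $O(1)$ to $S$. So $S\ll1+B_c(\sqrt N\log N,T)$.
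\end{proof}

\subsection{Induction on scales}

\begin{prop}\label{prop:induction}
For every $1\leq c\leq k$ and real $N\geq1$, we have $B_c(\sqrt N,N^{e_c})\ll N^\epsilon$. For large integers $N$ and $T\geq N^{e_c}$, we have $Q_c^+(N,T)\ll N^\epsilon$.
\end{prop}

\begin{proof}
Let $\beta_c$ be the infimum of those $\beta\geq0$ for which $B_c(\sqrt N,N^{e_c})\ll_\beta N^{c\beta}$, uniformly in $N\geq1$ and in all $X$ with the given $n$ and $\iota$. It is finite, since $Z_\tau(T)\ll P(\tau)$. Rounding $N$ up changes $N^{e_c}$ by a bounded factor, so it suffices to test this bound on large integers.

Apply the definition of $\beta_c$ with $N\log^2N$ in place of $N$. By \eqref{eq:decay} and the inequality after it,
\begin{equation}\label{eq:beta}
B_{c,a}(\sqrt N\log N,T)\ll(N^{e_c}/T)^a\,N^{c\beta_c+\epsilon}\qquad\text{for }T\geq N^{e_c}.
\end{equation}
Lemma~\ref{lem:compare} then gives
\begin{equation}\label{eq:Qbeta}
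Q_c^+(N,T)\ll N^{c\beta_c+\epsilon}\qquad\text{for }T\geq N^{e_c}.
\end{equation}
So we must show that $\beta=\max_c\beta_c$ is zero.

Suppose that $\beta>0$, and let $c$ be the largest index with $\beta_c=\beta$. Fix $0<\eta<\frac1{k+1}$ with $\eta ce_c<\beta$. Let $N$ be a large integer, let $N'$ and $N''$ be as in Proposition~\ref{prop:scales}, and put $T=N^{e_c}$.

Integrate Proposition~\ref{prop:scales} against the positive measure $N^{c\xi}\nu_T$. We have $c\xi-c(k-c)=c(c+\delta-\frac12)\leq ce_c$ and $N^{c\xi}\asymp(N'')^{(c+1)\xi}$. Since also $\nu_T(1)\ll1$, we obtain
\begin{equation}\label{eq:recursion}
Q_c(N,T)\ll1+(N/N')^{ce_c}\,Q_c(N',T)+Q_{c+1}(N'',T).
\end{equation}
The last term is absent if $c=k$. We bound the right side in three steps.

\emph{The term with $c+1$.} Since $e_{c+1}/(c+1)\leq e_c/c$, we have $T\geq(N'')^{e_{c+1}}$. Hence by \eqref{eq:Qbeta},
\[
Q_{c+1}(N'',T)\ll N^{c\beta_{c+1}+\epsilon}.
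\]

\emph{Partitions with exactly $c$ parts.} By Lemma~\ref{lem:compare},
\[
Q_c(N',T)\ll1+\sum_{a=0}^cB_{c,a}(\sqrt{N'}\log N',T).
\]
By \eqref{eq:beta} at the scale $N'$, the term $a=c$ is $\ll(N'/N)^{ce_c}(N')^{c\beta+\epsilon}$. The first factor cancels the loss in \eqref{eq:recursion} exactly.

\emph{Partitions with fewer parts.} The term $a=0$ is $O(1)$. Let $1\leq a<c$. Use $\sqrt{N'}\log N'\leq\sqrt N$, then Lemma~\ref{lem:weights}(3), and then \eqref{eq:beta} with $a$ in place of $c$. This gives
\[
B_{c,a}(\sqrt{N'}\log N',T)\ll N^{a(c-a)}B_{a,a}(\sqrt N,T)\ll N^{a(c-a+e_a-e_c)}N^{a\beta+\epsilon}.
\]
Since $e_a-a\leq e_c-c$, this is $\ll N^{(c-1)\beta+\epsilon}$.

Insert these bounds in \eqref{eq:recursion} and apply Lemma~\ref{lem:compare} once more. We get
\[
B_c(\sqrt N,N^{e_c})\ll N^\epsilon\left(N^{\eta ce_c+(c-1)\beta}+N^{(1-\eta)c\beta}+N^{c\beta_{c+1}}\right),
\]
again without the last term if $c=k$. By the choice of $\eta$ and $c$, each exponent in the bracket is strictly smaller than $c\beta$. For small $\epsilon$ this contradicts $\beta_c=\beta$.
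\end{proof}

\begin{proof}[\textbf{Proof of Theorems~\ref{thm:main} and~\ref{thm:density}}]
Let $T=K^{2e_c}$. The sum in Theorem~\ref{thm:main} is at most $\vol(X)\,T^{\rho-s_0}B_c(K,T)$, and $B_c(K,T)\ll K^\epsilon$ by Proposition~\ref{prop:induction}.

For Theorem~\ref{thm:density} take $c=k$ and $\rho-s_0=2\rho/r$. Then $W_k(\tau)\asymp\dim\tau$ and $2\rho e_k=k(n+\delta)$.
\end{proof}

\section{Bounds on cohomological dimensions}\label{sec:coh}

In this section we translate Theorem~\ref{thm:main} into bounds on $h^d(\mu)$, first on average and then for a single weight.

\subsection{Bounds on average}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:cohomology}}]
Apply Theorem~\ref{thm:main} with $c=d$ and $s_0=\rho-d$. By Proposition~\ref{prop:Matsushima},
\begin{equation}\label{eq:average}
\sum_{\mu_1\leq K}w(\mu)h^d(\mu)\ll\vol(X)\,K^{2de_d+\epsilon}.
\end{equation}
Also $\sum_{\mu_1\leq K}w(\mu)\asymp K^{d^2+\delta d}$. The number $2de_d-d^2-\delta d$ is the stated $\kappa$.
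\end{proof}

\subsection{Bounds for a single character}

In the highest non-tempered degree, dropping all but one term of \eqref{eq:average} loses too much. There we use the following estimate. Let $\Delta=\prod_{\alpha>0}|1-e^\alpha|$ on the maximal torus of $M$, where $\alpha$ runs over the positive roots.

\begin{prop}\label{prop:single}
Let $0<\vartheta<1$ be such that $\Delta^{2-1/\vartheta}$ is integrable on the torus. If $K$ is large, $\tau_1\leq K$ and $T=K^{2\vartheta e_k}$, then $\nu_T(|\chi_\tau|)\ll_\vartheta K^\epsilon$.
\end{prop}

\begin{proof}
Let $N=\lfloor K^{2\vartheta}\rfloor$ and $U=\{g\in M:\|g-1\|\leq N^{-1/2}\}$. Since $\dim M=2k\xi$, we have $\vol(U)\asymp N^{-k\xi}$. The function $F_{k,N}=\prod_j(1-x_j)^N$ is $\gg1$ on $U$. As $\nu_T$ is invariant under conjugation by $O(n-1)$, Proposition~\ref{prop:induction} gives, for every $g\in M$,
\begin{equation}\label{eq:Haar}
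\nu_T(gU)\ll\int F_{k,N}(g^{-1}g')\,d\nu_T(g')\leq\sum_\sigma b(\sigma)|\nu_T(\chi_\sigma)|\ll K^\epsilon\vol(U).
\end{equation}

Next we bound $\chi_\tau$ pointwise. The Weyl numerator $\chi_\tau\prod_{\alpha>0}(1-e^{-\alpha})$ is a bounded trigonometric polynomial of degree $O(K)$. By Bernstein's inequality, each division by one of its factors $1-e^{-\alpha}$ multiplies the supremum norm by $O(K)$. At a given point, divide by the factors which are smaller than $1/K$ there. This gives
\[
|\chi_\tau|\ll\prod_{\alpha>0}\bigl(K^{-1}+|1-e^\alpha|\bigr)^{-1}\ll\Phi:=\prod_{\alpha>0}\bigl(K^{-\vartheta}+|1-e^\alpha|\bigr)^{-1/\vartheta}.
\]

On a set $gU$ the rotation angles vary by $O(K^{-\vartheta})$, so the class function $\Phi$ varies by a bounded factor. By \eqref{eq:Haar} and the Weyl integration formula,
\[
\nu_T(\Phi)\ll\int_M\Phi(g)\frac{\nu_T(gU)}{\vol(U)}\,dg\ll K^\epsilon\int\Delta^{2-1/\vartheta}\ll K^\epsilon.\qedhere
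\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:Gromov}}]
Put $K=\mu_1+1$, which we may assume is large. We must show that $h^d(\mu)\ll\vol(X)K^{2d^2(n-d)/(n-1)+\epsilon}$.

For regular $\mu$ we have $w(\mu)\asymp K^{d^2-d+\delta d}$. So \eqref{eq:average} gives $h^d(\mu)\ll\vol(X)K^{\kappa+d+\epsilon}$. In the three cases of Theorem~\ref{thm:cohomology}, the inequality $\kappa+d\leq2d^2(n-d)/(n-1)$ is equivalent respectively to
\[
(d-1)(n-1-2d)\geq0,\qquad2d\leq n-3,\qquad d(n-1-2d)\geq n-1.
\]
This settles $d\leq k-1$ for even $n$, and $2\leq d\leq k-2$ for odd $n$.

It remains to treat $d=k$ for even $n$ and $d=k-1$ for odd $n$. Define $T$ by $T^\rho=K^{d(n-d)}$, and define $\vartheta$ by $T=K^{2\vartheta e_k}$. Then
\[
\vartheta=\frac{k+2}{2k+3}\quad(n\text{ even}),\qquad\vartheta=\frac{(k-1)(k+2)}{k(2k+1)}\quad(n\text{ odd}).
\]
Thus $\frac12\leq\vartheta<1$ unless $n=5$ or $n=7$. For $n=5$ we have $2-1/\vartheta=-\frac12$, and the two positive roots are linearly independent. For $n=7$ we have $2-1/\vartheta=-\frac1{10}$, and there are six positive roots, so H\"older's inequality applies. In every case $\Delta^{2-1/\vartheta}$ is integrable.

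Let $\tau$ be as in Proposition~\ref{prop:Matsushima}. Since $\tau_d\geq2$, there is no $\sigma\prec\tau$. By Lemma~\ref{lem:weights}(1), $P(\tau)\ll K^{d(n-d)}=T^\rho$. Hence \eqref{eq:Fourier} and Proposition~\ref{prop:single} give $Z_\tau(T)\ll K^\epsilon$. Therefore $h^d(\mu)\ll\vol(X)\,T^dK^\epsilon$, as required.
\end{proof}

\section{Arithmetic manifolds and closed geodesics}\label{sec:appl}

In this section we show that the exponent $d^2$ is attained, and we state the geometric form of our estimates.

\subsection{Theta lifts}

The following argument is Li's \cite{Li90,Li92}; it is used in the level aspect in \cite{CM}. We need only check that the level can be chosen independently of $\mu$.

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:sharp}}]
Let $\mathcal{V}$ be the anisotropic quadratic space $\langle1,\ldots,1,-\sqrt2\rangle$ of dimension $n+1$ over $\mathbb{Q}(\sqrt2)$. Let $\omega$ be the Weil representation of $O(\mathcal{V})\times Mp_{2d}$. Let $\pi_\mu$ be the holomorphic discrete series of $Mp_{2d}(\mathbb{R})^2$ of weight $(\mu_i+\frac{n+1}2)_i$ at the indefinite place and of scalar weight $\frac{n+1}2$ at the definite place. Its formal degree is
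\[
\deg\pi_\mu\asymp\prod_{i<j\leq d}(l_i^2-l_j^2)\prod_{i\leq d}l_i,\qquad l_i=\mu_i+\tfrac{n+1}{2}-i.
\]
This is a polynomial of degree $d^2$. So it suffices to find $X$ with $h^d(\mu)\gg\deg\pi_\mu$ for all $\mu$. We use two known facts.
\begin{enumerate}
\item The representation $\pi_\mu$ occurs discretely in $\omega_\infty$, and its lift is obtained by integrating matrix coefficients. The lift is irreducible, is trivial on $O(n+1)$, and contains the representation of Proposition~\ref{prop:Matsushima} on restriction to $G$ (\cite{Li90}, see also \cite{BMM}).
\item Since $n+1>4d+2$, the Rallis inner product formula holds with absolute convergence \cite{Li92}. For a cusp form $f$ and a Schwartz function $\varphi$, it states that $\|\theta_\varphi(f)\|^2$ is a fixed positive multiple of
\[
\int_{Sp_{2d}(\mathbb{A})}\langle\omega(h)\varphi,\varphi\rangle\,\overline{\langle hf,f\rangle}\,dh.
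\]
\end{enumerate}

Let $S$ be a finite set of finite places containing the place above $2$. For $v\notin S$, let $\mathcal{K}_v$ be hyperspecial and let $\varphi_v$ be the standard function. If $q_v$ is the size of the residue field, the Cartan decomposition gives
\[
\int|\langle\omega(h)\varphi_v,\varphi_v\rangle|\,dh=1+O\bigl(q_v^{2d-(n+1)/2}\bigr).
\]
We take $S$ so large that the product of these integrals is less than $\frac32$.

For $v\in S$, the Witt index of $\mathcal{V}_v$ is at least $2d$. So $\omega_v$ has a mixed model on vector-valued functions of a $2d\times2d$ matrix, with $Sp_{2d}$ acting on the matrix by multiplication. Take $\varphi_v$ to be the indicator function of a small principal congruence subgroup of $GL_{2d}$, times a fixed vector. Its matrix coefficient is then a positive multiple of the indicator function of a principal congruence subgroup $\mathcal{K}_v$ of $Sp_{2d}$, lifted to $Mp_{2d}$. We may take $\mathcal{K}_v$ as small as we like.

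Let $\mathcal{S}_\mu$ be the space of cusp forms which are fixed by $\prod_v\mathcal{K}_v$ and are lowest weight vectors of type $\pi_\mu$. Its reproducing kernel is $\deg\pi_\mu$ times a Poincar\'e series of the normalized lowest weight matrix coefficient. In absolute value this coefficient is bounded by the one for $\mu=0$, which is integrable because $\frac{n+1}2>2d$. So we can fix the $\mathcal{K}_v$, independently of $\mu$, such that on the diagonal near the identity the non-trivial terms sum to less than half the trivial term. Integrating over this neighbourhood gives $\dim\mathcal{S}_\mu\gg\deg\pi_\mu$.

Now let $f\in\mathcal{S}_\mu$ in the integral of (2). The places in $S$ contribute a positive constant. By (1), so do the infinite places for a suitable $\varphi_\infty$. The remaining places contribute at least $\frac12\|f\|^2$. Hence the theta lift is injective on $\mathcal{S}_\mu$.

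The lifts are fixed by an open compact subgroup of $O(\mathcal{V})(\mathbb{A}_f)$ which does not depend on $\mu$. They therefore live on a fixed finite union of commensurable arithmetic quotients of $O(n,1)$. A common closed oriented manifold cover $X$ satisfies $h^d(\mu)\gg\deg\pi_\mu$.
\end{proof}

\begin{rem}
We do not know whether a non-arithmetic manifold can attain the exponent $d^2$.
\end{rem}

\subsection{Application to holonomy}

The holonomies of closed geodesics equidistribute in $M$ \cite{SW,MMO}; see \cite{DM} for shrinking targets when $n=3$. The set of $g\in M$ with $\theta_c\leq1/K$ has Haar measure $\asymp K^{-c(2c+2\delta-1)}$. We obtain the corresponding upper bound down to exponentially small scales. For fixed $c$, the range does not deteriorate as $n$ grows.

\begin{cor}\label{cor:holonomy}
Let $1\leq c\leq k$, $K\geq2$ and $R\geq2e_c\log K$. The number of primitive closed geodesics of $X$ with length in $[R,R+1]$ and with at least $c$ holonomy angles in $[0,1/K]$ is
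\[
\ll\vol(X)\,K^{-c(2c+2\delta-1)+\epsilon}\,\frac{e^{(n-1)R}}{R}.
\]
\end{cor}

\begin{proof}
Let $N=\lfloor K^2\rfloor$ and $\log T\in[R,R+1]$. On the set $\{\theta_c\leq1/K\}$ we have $x_c\leq1/N$, so $F_{c,N}\gg N^{-c(k-c)}$ by Lemma~\ref{lem:pointwise}. By Proposition~\ref{prop:induction}, this set has $\nu_T$-measure
\[
\ll N^{c(k-c)-c\xi+\epsilon}=N^{-c(c+\delta-\frac12)+\epsilon}.
\]
For bounded $N$ the same bound follows from $\nu_T(1)\ll1$.

A primitive geodesic whose length is within a small constant of $\log T$ has $\nu_T$-mass $\gg Re^{-(n-1)R}/\vol(X)$. Boundedly many values of $T$ cover the interval $[R,R+1]$, and the claim follows.
\end{proof}

\begin{thebibliography}{MMO}

\bibitem[AB]{AB} E. Assing and V. Blomer, \emph{The density conjecture for principal congruence subgroups}, Duke Math. J. 173 (2024).

\bibitem[AJ]{AJ} E. Assing and S. Jana, \emph{On the spectral aspect density hypothesis and application}, arXiv:2504.12150.

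\bibitem[BMM]{BMM} N. Bergeron, J. Millson and C. M{\oe}glin, \emph{Hodge type theorems for arithmetic manifolds associated to orthogonal groups}, Int. Math. Res. Not. (2017).

\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem[BO]{BO} U. Bunke and M. Olbrich, \emph{Selberg zeta and theta functions}, Akademie Verlag, 1995.

\bibitem[CD]{CD} L. Clozel and P. Delorme, \emph{Le th\'eor\`eme de Paley--Wiener invariant pour les groupes de Lie r\'eductifs}, Invent. Math. 77 (1984); II, Ann. Sci. \'Ecole Norm. Sup. 23 (1990).

\bibitem[Col]{Col} D. Collingwood, \emph{Representations of rank one Lie groups}, Pitman, 1985.

\bibitem[CM]{CM} M. Cossutta and S. Marshall, \emph{Theta lifting and cohomology growth in $p$-adic towers}, Int. Math. Res. Not. (2013).

\bibitem[DM]{DM} L. Dever and D. Mili\'cevi\'c, \emph{Ambient prime geodesic theorems on hyperbolic $3$-manifolds}, arXiv:2004.11774.

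\bibitem[EGG]{EGG} S. Evra, M. Gerbelli-Gauthier and H. P. A. Gustafsson, \emph{The cohomological Sarnak--Xue density hypothesis for $SO_5$}, arXiv preprint, 2023.

\bibitem[FGT]{FGT} T. Finis, F. Grunewald and P. Tirao, \emph{The cohomology of lattices in $SL(2,\mathbb{C})$}, Experiment. Math. 19 (2010).

\bibitem[Fu]{Fu} W. Fu, \emph{Sharp bounds on multiplicities of Bianchi modular forms}, Ann. of Math. 200 (2024).

\bibitem[GS]{GS} L. Guerrero S\'anchez and H. Souza, \emph{Asymptotics of rational representations for algebraic groups}, arXiv:2405.17360.

\bibitem[Hir]{Hir} T. Hirai, \emph{On irreducible representations of the Lorentz group of $n$-th order}, Proc. Japan Acad. 38 (1962).

\bibitem[KS]{KS} A. W. Knapp and E. M. Stein, \emph{Intertwining operators for semisimple groups}, Ann. of Math. 93 (1971).

\bibitem[Li90]{Li90} J.-S. Li, \emph{Theta lifting for unitary representations with nonzero cohomology}, Duke Math. J. 61 (1990).

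\bibitem[Li92]{Li92} J.-S. Li, \emph{Non-vanishing theorems for the cohomology of certain arithmetic quotients}, J. Reine Angew. Math. 428 (1992).

\bibitem[MMO]{MMO} G. Margulis, A. Mohammadi and H. Oh, \emph{Closed geodesics and holonomies for Kleinian manifolds}, Geom. Funct. Anal. 24 (2014).

\bibitem[Mar]{Mar} S. Marshall, \emph{Bounds for the multiplicities of cohomological automorphic forms on $GL_2$}, Ann. of Math. 175 (2012).

\bibitem[MS]{MS} S. Marshall and S. W. Shin, \emph{Endoscopy and cohomology of $U(n,1)$}, arXiv:1804.05047.

\bibitem[Mil]{Mil} J. Millson, \emph{The cohomology with local coefficients of compact hyperbolic manifolds}, arXiv:math/0306296.

\bibitem[SW]{SW} P. Sarnak and M. Wakayama, \emph{Equidistribution of holonomy about closed geodesics}, Duke Math. J. 100 (1999).

\bibitem[SX]{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991).

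\bibitem[Wal]{Wal} N. Wallach, \emph{On the Selberg trace formula in the case of compact quotient}, Bull. Amer. Math. Soc. 82 (1976).

\end{thebibliography}
\end{document}
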